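\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\bC{\mathbb C}
\def\bR{\mathbb R}
\def\bZ{\mathbb Z}
\def\bP{\mathbb P}
\def\mX{\mathcal X}
\def\mL{\mathcal L}
\def\mO{\mathcal O}
\def\mM{\mathcal M}
\def\mP{\mathcal P}
\def\bfM{\mathbf M}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Chow stable Fano manifolds without K\"ahler--Einstein metrics]{Asymptotically Chow stable Fano manifolds without K\"ahler--Einstein metrics}
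\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an explicit Fano manifold whose automorphism group is finite, whose tangent bundle is stable and whose pluri-anticanonical embeddings of large degree are all Chow stable, but which has no K\"ahler--Einstein metric. Thus Yau's conjecture is false when stability is understood in the classical sense of geometric invariant theory. We also show that the converse of Donaldson's theorem on balanced metrics fails for polarized manifolds of every dimension at least two. Both results follow from a criterion for the asymptotic Chow stability of a manifold which degenerates smoothly to a manifold of constant scalar curvature.
\end{abstract}

\maketitle

\section{Introduction}

The existence of a K\"ahler--Einstein metric on a Fano manifold is governed by a stability condition, and the first candidate for this condition came from geometric invariant theory. In~\cite[Problem 65]{Yau}, Yau proposed that a Fano manifold should be K\"ahler--Einstein exactly when it is stable in the sense of that theory, has a stable tangent bundle and has a reductive automorphism group. The classical meaning of the first requirement is the following one, due to Mumford.

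\begin{definition}
A polarized manifold $(X,L)$ is {\it asymptotically Chow stable} if, for every large $k$, the Chow point of $X\subset\bP(H^0(X,L^k)^*)$ is stable under the special linear group.
\end{definition}

Donaldson~\cite{Do01} proved one direction of this proposal: if $\Aut(X,L)$ is discrete and $c_1(L)$ contains a K\"ahler metric of constant scalar curvature (cscK), then $(X,L)$ is asymptotically Chow stable. The existence problem for Fano manifolds was later solved in terms of another notion, K-polystability~\cite{Ti97,Do02,CDS,Ti15}. For general polarizations it has now been solved in terms of uniform K-stability~\cite{Tr}, while K-polystability has turned out to be too weak~\cite{Liu}. These results leave the converse of Donaldson's theorem undecided, because asymptotic Chow stability is only known to imply K-{\it semi}stability, see~\cite{RT}. We show that this converse is false, even for Fano manifolds.

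\begin{theorem}\label{theoFANO}
Let $X\subset\bP^{27}\times\bP^{11}\times\bP^{15}$, with homogeneous coordinates $[x:x']$, $[y]$, $[y']$, be defined by
\[
\sum_{j=1}^{12}x_jy_j^2+\Big(\sum_{l=1}^{16}x'_l\Big)\Big(\sum_{j=1}^{12}y_j\Big)^2=0,\qquad \sum_{l=1}^{16}x'_l\,(y'_l)^7=0 .
\]
Then $X$ is a Fano manifold of dimension $51$ with finite automorphism group and slope stable tangent bundle, and $(X,-K_X)$ is asymptotically Chow stable. However, $X$ admits no K\"ahler--Einstein metric.
\end{theorem}

Chow stability implies Hilbert stability~\cite{RT}, so $X$ is also asymptotically Hilbert stable. We have not tried to minimize its dimension. For general polarizations, the phenomenon appears in the lowest possible dimension.

\begin{theorem}\label{theoSURF}
Let $c_1,\dots,c_4$ be distinct points of a curve $C$ of genus $2$. Let $X$ be the blow-up of $C\times\bP^1$ at $(c_1,1)$, $(c_2,0)$, $(c_3,\infty)$, $(c_4,\infty)$, with exceptional curves $E_1,\dots,E_4$, and put
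\[
L=D\boxtimes\mO(5)-3E_1-E_2-2E_3-2E_4,\qquad \deg D=9 .
\]
Then $L$ is ample, $X$ has no non-zero holomorphic vector field and $(X,L)$ is asymptotically Chow stable, but $c_1(L)$ contains no cscK metric.
\end{theorem}

\begin{corollary}\label{coroDIM}
In every dimension $n\geq2$, there is an asymptotically Chow stable polarized manifold with no non-zero holomorphic vector field and no cscK metric.
\end{corollary}

The mechanism is best seen on polytopes. A polarized toric manifold with moment polytope $P$ has vanishing Futaki invariant when $P$ and $\partial P$ have the same center of mass. In the monotone case this is all that is needed for a K\"ahler--Einstein metric~\cite{WZ}, and Legendre~\cite{Leg} showed that a suitable labelling achieves it on every simple polytope. Chow stability involves a third point, the center of mass of $P\cap k^{-1}\bZ^n$. The first two points may agree while the third one does not. This discrepancy is the obstruction of Mabuchi and Futaki~\cite{Ma,Fu}. It is non-zero on a toric K\"ahler--Einstein manifold found by Nill and Paffenholz~\cite{NP}, which is therefore Chow unstable~\cite{OSY}; see~\cite{DVZ} for cscK examples. We use the discrepancy in the opposite way: when it has the right sign, it makes an unstable manifold deform to a {\it stable} one. Toric Fano manifolds are rigid~\cite{BB}, so we must work with smaller tori.

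To give a precise statement, we call {\it smooth degeneration} of $(X,L)$ a test configuration $(\mX,\mL)\to\bC$ whose projection is a submersion. Thus $\mL$ is relatively ample, $\bC^*$ acts on $(\mX,\mL)$ over the action $t\mapsto\lambda t$, and the fiber $(X_t,L_t)$ at $t=1$ is $(X,L)$. We let $\bC^*$ act on sections by pull-back, so that the function $t$ has weight $+1$. Let $N_k$ and $w_k$ be the dimension and the total weight of $H^0(X_0,L_0^k)$. Both are polynomials for $k$ large. We set
\begin{equation}\label{defCH}
\overline H=\lim_{k\to\infty}\frac{w_k}{kN_k},\qquad \Ch_k=\frac{w_k}{kN_k}-\overline H .
\end{equation}
The number $\Ch_k$ is the {\it Chow weight}. The coefficient of $1/k$ in its expansion is the Donaldson--Futaki invariant. It is a multiple of the Futaki invariant of $X_0$, so it vanishes when $X_0$ is cscK~\cite{Do02}.

\begin{theorem}\label{theoCRIT}
Let $(\mX,\mL)$ be a smooth degeneration of $(X,L)$. Let $\Gamma$ be a finite group of automorphisms of $(\mX,\mL)$ which preserves each fiber and commutes with $\bC^*$. Assume that
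\begin{itemize}
\item[(i)] $X$ has no non-zero holomorphic vector field,
\item[(ii)] $\bC^*$ acts non-trivially on $X_0$ and its generator spans the space of $\Gamma$--invariant holomorphic vector fields of $X_0$,
\item[(iii)] $c_1(L_0)$ contains a $\Gamma\times S^1$--invariant cscK metric $\omega_0$,
\item[(iv)] $\Ch_k>0$ for all large $k$.
\end{itemize}
Then $(X,L)$ is asymptotically Chow stable and $c_1(L)$ contains no cscK metric. Moreover, the balanced metrics of $(X,L^k)$, divided by $k$, converge to $(X_0,\omega_0)$ in the Lipschitz topology.
\end{theorem}

The closest earlier examples that we know of are the following. Tian's deformations of the Mukai--Umemura threefold~\cite{Ti97} have finite automorphism group and no K\"ahler--Einstein metric, but their degenerations come from $\mathrm{SL}_2$, so $\Ch_k=0$ and they are not asymptotically Chow stable. Keller~\cite{Ke} studied ruled surfaces which are asymptotically Chow semistable without being polystable. Keller and Ross~\cite{KR} used Gieseker stable bundles to get Chow stable embeddings of manifolds which are not asymptotically Chow stable.

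Theorem~\ref{theoCRIT} is an analogue for manifolds of the fact that a strictly slope semistable bundle can be Gieseker stable; compare~\cite{Leung}, and~\cite{De} for a related wall-crossing of metrics. Its proof combines the finite dimensional reduction of Sz\'ekelyhidi and Br\"onnle~\cite{Sz,Br} with the perturbation scheme of Donaldson~\cite{Do01} and the estimate of Phong and Sturm~\cite{PS}. The new point is to let the fiber depend on $k$. We choose $t_k\to0$ so that the obstruction to constant scalar curvature on $X_{t_k}$ cancels the Chow weight. All these fibers are isomorphic to $X$, and the estimates deteriorate only by a power of $k$ as they approach $X_0$.

\section{Weights, balanced embeddings and valuations}\label{sectBACK}

Throughout, $n=\dim_\bC X$ and $d\mathrm v$ is the volume form of the metric at hand. A Hermitian metric $e^{-\phi}$ has curvature form $\frac{\sqrt{-1}}{2\pi}\partial\bar\partial\phi$. If this form is positive, the {\it Bergman density} is $\rho_k=\sum_i|s_i|^2$, where $(s_i)$ is an $L^2$--orthonormal basis of sections of the $k$-th power of the bundle.

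\subsection{Hamiltonians and weights}
Given a smooth degeneration, restrict the action to $\lambda=e^{\sigma/2}$, $\sigma\in\bR$, and let $\xi$ be the real vector field generating this flow. The {\it Hamiltonian} $H$ of a Hermitian metric on $\mL$, or on $L_0$, is defined by
\[
\frac{d}{d\sigma}\Big|_{\sigma=0}\log|\lambda\cdot\ell|^2=-H ,\qquad 0\ne\ell\in\mL .
\]
For an $S^1$--invariant metric on $L_0$ with positive curvature, $\xi|_{X_0}$ is a fixed multiple of the gradient of $H$.

\begin{lemma}\label{lemWEIGHT}
For such a metric on $L_0$, we have
\[
w_k=\int_{X_0}(kH-\dv\xi)\,\rho_k\,d\mathrm v .
\]
In particular, the mean value of $H$ is $\overline H$.
\end{lemma}

\begin{proof}
A section $s$ of weight $a$ satisfies $\xi\cdot|s|^2=(a-kH)|s|^2$. The divergence theorem gives $\int(a-kH+\dv\xi)|s|^2d\mathrm v=0$, and we sum over an orthonormal basis of weight vectors. The last claim follows since $k^{-n}\rho_k\to1$, see Theorem~\ref{theoBERG}.
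\end{proof}

\subsection{Balanced embeddings}
For a submanifold $X\subset\bP^{N-1}$ with the induced Fubini--Study metric, put
\[
\bfM_{ij}=\int_X\frac{z_i\bar z_j}{|z|^2}\,d\mathrm v .
\]
We say that $X$ is {\it balanced} if $\bfM$ is a scalar matrix. By Zhang's Theorem~\cite{Zh}, the Chow point of $X$ is polystable if and only if some translate of $X$ is balanced. It is then stable if its stabilizer is finite.

A Hermitian matrix $B$, with operator norm $\|B\|$, defines a function $h_B=\langle Bz,z\rangle/|z|^2$ and a holomorphic vector field $V_B$ on $\bP^{N-1}$. Up to universal constants, $V_B$ is the gradient of $h_B$ and $|V_B|^2=h_{B^2}-h_B^2$. Along $X$ we write $V_B=V_B^\top+V_B^\perp$ for the tangent and normal components.

\begin{lemma}\label{lemBAL}
There is $c_n>0$ with the following property. Let $0<r\le1$, and assume that every traceless Hermitian $B$ satisfies
\[
\Big|\int_Xh_B\,d\mathrm v\Big|\leq\varepsilon\|B\|,\qquad \int_X|V_B^\perp|^2d\mathrm v\geq\eta\|B\|^2 .
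\]
If $\varepsilon<c_n\eta r$, then $e^BX$ is balanced for some such $B$ with $\|B\|<r$.
\end{lemma}

\begin{proof}
Let $F(B)$ be the logarithm of the Chow norm of $e^BX$, see~\cite{Zh,PS}. Its critical points give the balanced translates. Up to positive constants depending only on $n$,
\[
\frac{d}{ds}F(sB)=\int_{e^{sB}X}h_B\,d\mathrm v,\qquad \frac{d^2}{ds^2}F(sB)=\int_{e^{sB}X}|V_B^\perp|^2d\mathrm v .
\]
The map $e^{sB}$ preserves $V_B$ and is $e^{2s\|B\|}$--bi-Lipschitz, and $|V_B^\perp|$ is the distance from $V_B$ to the tangent space of the submanifold. So for $\|B\|=r$ and $s\in[0,1]$, the second derivative is at least a dimensional constant times $\eta r^2$. For suitable $c_n$ we get $F(B)>F(0)$ whenever $\|B\|=r$. Hence $F$ has a local minimum in the open ball of radius $r$.
\end{proof}

\subsection{Valuations}
Let $v$ be a divisorial valuation on a Fano manifold $X$ and $A_X(v)$ its log discrepancy. Following~\cite{BJ}, put
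\[
S_X(v)=\lim_{k\to\infty}\frac1{k\,h^0(-kK_X)}\max\sum_iv(s_i),
\]
the maximum being over all bases $(s_i)$ of $H^0(X,-kK_X)$. The next lemma uses the degeneration to monomials that is standard for toric varieties, see~\cite{BJ}.

\begin{lemma}\label{lemBASIS}
Let $v$ be a divisorial or trivial valuation on $Y=\bP^{r-1}\times\bP^{r'-1}$. Every basis $f_1,\dots,f_m$ of $H^0(Y,\mO(p,p'))$ satisfies
\[
\frac1m\sum_iv(f_i)\leq\max\Big(\frac pr,\frac{p'}{r'}\Big)A_Y(v).
\]
\end{lemma}

\begin{proof}
The sum is largest for the bases adapted to the filtration defined by $v$. Two filtrations always have a common adapted basis. So we may assume that the $f_i$ have distinct leading monomials for the lexicographic order. Then a one-parameter subgroup of the torus of $Y$ degenerates $\prod f_i$ to the product of all the monomials. The divisor of this limit is supported on the coordinate hyperplanes, with multiplicity $mp/r$ on those of the first factor and $mp'/r'$ on the others. By semicontinuity~\cite{DK}, the log canonical threshold of $\prod f_i$ is at least $1/(m\max(p/r,p'/r'))$, which is the claim.
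\end{proof}

\section{Some classical theorems}

\subsection{The Bergman density}
We scale the scalar curvature $\Scal$ by a positive universal constant, so that no constant appears below.

\begin{theorem}[{\cite[Theorem 1.1]{DLM}}]\label{theoBERG}
There are universal polynomials $\mathcal A_j$ in the curvature and its covariant derivatives, with $\mathcal A_1=\Scal$, such that for all $q$ and $\ell$
\[
\rho_k=k^n+\mathcal A_1k^{n-1}+\dots+\mathcal A_qk^{n-q}+O(k^{n-q-1})\quad\mbox{in }C^\ell .
\]
The estimate is uniform when the complex structures and the metrics vary in a smooth compact family.
\end{theorem}

\subsection{The K-energy}
The K-energy $\mM$ of $(X,L)$ is defined, on positively curved metrics $e^{-\Phi}$, by $\delta\mM=-\int_X\delta\Phi\,(\Scal-\overline{\Scal})\,d\mathrm v$. Let $d$ be the path distance associated to the norm $\|\delta\Phi\|_{L^2}$.

\begin{theorem}[\cite{Ch}]\label{theoCHEN}
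For any two such metrics,
\[
\mM(\Phi')\geq\mM(\Phi)-d(\Phi,\Phi')\,\|\Scal(\Phi)-\overline{\Scal}\|_{L^2}.
\]
\end{theorem}

\begin{theorem}[\cite{St}]\label{theoSTOPPA}
If $\Aut(X,L)$ is discrete and $c_1(L)$ contains a cscK metric, then every non-trivial normal test configuration has positive Donaldson--Futaki invariant.
\end{theorem}

\subsection{Two existence theorems}
A non-trivial special test configuration of a Fano manifold $X$ defines a divisorial valuation $v$, which determines it. Its Donaldson--Futaki invariant is a positive multiple of $A_X(v)-S_X(v)$, see~\cite{Fj}. The theorem of Datar and Sz\'ekelyhidi therefore has the following consequence.

\begin{theorem}[\cite{DS}]\label{theoDS}
Let $G$ be a reductive group of automorphisms of a Fano manifold $X$. Assume that $A_X(v)\geq S_X(v)$ for every $G$--invariant divisorial valuation $v$, with equality only if $v$ is proportional to the valuation of a one-parameter subgroup of $\Aut(X)$. Then $X$ is K\"ahler--Einstein.
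\end{theorem}

\begin{theorem}[\cite{LB}, {\cite[\S3]{LS}}]\label{theoLS}
Let $X$ be a blown-up ruled surface over a curve of genus at least $2$, with a non-trivial semi-free $\bC^*$--action. A K\"ahler class $\Omega$ with $c_1(X)\cdot\Omega=0$ and vanishing Futaki invariant contains an $S^1$--invariant scalar-flat K\"ahler metric.
\end{theorem}

\section{Proof of Theorem~\ref{theoCRIT}}

By (i) and (ii), $X_0$ is not isomorphic to $X$, so the test configuration is non-trivial. By (iii), its Donaldson--Futaki invariant is zero. Theorem~\ref{theoSTOPPA} shows that $c_1(L)$ contains no cscK metric. It remains to construct the balanced embeddings.

\subsection{Metrics on the nearby fibers}
Choose a smooth $\Gamma$--invariant metric $h$ on $\mL$ whose restriction to $X_0$ has curvature $\omega_0$. This restriction is $S^1$--invariant. Let $H$ be the Hamiltonian of $h$ and put
\[
u=H|_{X_0}-\overline H .
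\]
This function is invariant under $\Gamma\times S^1$, has mean zero and is not constant.

From now on $t$ is real and $t\in[0,t_0]$, with $t_0$ small. We fix a smooth $\Gamma$--equivariant trivialization of the family over this interval, and so regard functions on $X_0$, such as $u$, as functions on $X_t$. We write $\Scal(t,\psi)$ for the scalar curvature of the metric on $X_t$ defined by $he^{-\psi}$. Let $\mathcal E$ be the space of $\Gamma$--invariant functions of class $C^{4,\alpha}$ which are $L^2(\omega_0)$--orthogonal to $1$ and $u$.

\begin{lemma}\label{lemIFT}
For $t_0$ small, there are $\psi_t\in\mathcal E\cap C^\infty$ and real numbers $b(t)$, $c(t)$, smooth in $t$, such that $\psi_0=0$, $c(0)=0$ and
\begin{equation}\label{eqREL}
\Scal(t,\psi_t)=b(t)+c(t)\,u .
\end{equation}
The linearization $\mP_t:\mathcal E\times\bR^2\to C^{\alpha}(X_0)^\Gamma$ of the map $(\psi,b,c)\mapsto\Scal(t,\psi)-b-cu$ at this solution is an isomorphism.
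\end{lemma}

\begin{proof}
At the cscK metric $\omega_0$, the linearization of the scalar curvature is a negative multiple of the Lichnerowicz operator. This operator is elliptic and self-adjoint, and its kernel consists of the functions with holomorphic gradient. By (ii), the real $\Gamma$--invariant part of the kernel is spanned by $1$ and $u$. So $\mP_0$ is an isomorphism. We conclude by the implicit function theorem and elliptic regularity.
\end{proof}

The argument for the next lemma is the one used to bound the K-energy near a cscK manifold, see~\cite{To}.

\begin{lemma}\label{lemSIGN}
For $t_0$ small, $c(t)<0$ for all $t\in(0,t_0]$.
\end{lemma}

\begin{proof}
For $t>0$, the fiber $X_t\simeq X$ has no cscK metric, so $c(t)\neq0$. Hence $c$ has a constant sign on $(0,t_0]$.

Write $t=e^{\sigma/2}$. Let $e^{-\Phi_\sigma}$ be the metric on $L$ obtained by pulling back $he^{-\psi_t}$ by the action of $t$, which maps $X$ to $X_t$. Then $\partial_\sigma\Phi_\sigma$ is the pull-back of $H+\xi\cdot\psi$, where $\psi=(\psi_t)$ is seen as a function on $\mX|_{[0,t_0]}$. The vector field $\xi$ is tangent to $X_0$, on which $\psi$ vanishes. Therefore
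\[
H+\xi\cdot\psi=\overline H+u+O(t)\quad\mbox{on }X_t .
\]
By~\eqref{eqREL}, $\Scal-\overline{\Scal}=c(t)(u-\bar u_t)$, where $\bar u_t=O(t)$ is the mean value of $u$ on $X_t$. It follows that
\[
\frac{d}{d\sigma}\mM(\Phi_\sigma)=-c(t)\Big(\int_{X_0}u^2d\mathrm v+O(t)\Big).
\]
We take $t_0=e^{\sigma_0/2}$ so small that the last factor is positive. If $c$ were positive, $\mM(\Phi_\sigma)$ would increase strictly as $\sigma\to-\infty$. On the other hand, $\partial_\sigma\Phi_\sigma$ is bounded and $c(t)=O(t)$, so Theorem~\ref{theoCHEN} gives
\[
\mM(\Phi_\sigma)\leq\mM(\Phi_{\sigma_0})+C(\sigma_0-\sigma)e^{\sigma/2}.
\]
The right hand side tends to $\mM(\Phi_{\sigma_0})$ as $\sigma\to-\infty$, a contradiction.
\end{proof}

\subsection{The choice of the fiber}
Fix an integer $q\geq n$, to be specified at the end. Constants may depend on $q$, but not on $k$ or $t$.

\begin{lemma}\label{lemAPPROX}
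There are polynomials $\psi_{t,k}$, $b_k(t)$, $c_k(t)$ in $1/k$, with coefficients smooth in $t\in[0,t_0]$ and constant terms $\psi_t$, $b(t)$, $c(t)$, such that the Bergman density of $he^{-\psi_{t,k}}$ on $X_t$ satisfies
\begin{equation}\label{eqAPPROX}
k^{1-n}\rho_k=k+b_k(t)+c_k(t)\,u+O(k^{-q-1})
\end{equation}
in $C^4$, uniformly in $t$. The functions $\psi_{0,k}$ are $S^1$--invariant.
\end{lemma}

\begin{proof}
We follow~\cite{Do01}. Put $\psi_{t,k}=\psi_t+\sum_{j=1}^qk^{-j}\psi^{(j)}_t$, and similarly for $b_k$ and $c_k$. Apply Theorem~\ref{theoBERG} and expand $k^{1-n}\rho_k-k-b_k-c_ku$ in powers of $1/k$. The constant term vanishes by~\eqref{eqREL}. The coefficient of $k^{-j}$ is $\mP_t(\psi_t^{(j)},b^{(j)},c^{(j)})$ plus a smooth $\Gamma$--invariant function determined by the previous terms. Since $\mP_t$ is invertible, we can make these coefficients vanish one after the other, in a unique way. At $t=0$ all the data are $S^1$--invariant, hence so is the solution.
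\end{proof}

\begin{lemma}\label{lemFIBER}
There is $\delta>0$ such that, for all large $k$, the function $c_k$ vanishes at some $t_k\in[\delta k^{-n},t_0]$. Moreover $t_k\to0$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lemWEIGHT} to the metric $he^{-\psi_{0,k}}$ on $L_0$, whose Hamiltonian $H_k$ satisfies $H_k-\overline H=u+O(1/k)$. We get
\[
w_k-k\overline HN_k=\int_{X_0}\big(k(H_k-\overline H)-\dv\xi\big)\rho_k\,d\mathrm v .
\]
The first factor of the integrand has mean zero, so the constant terms of~\eqref{eqAPPROX} do not contribute. Thus
\[
w_k-k\overline HN_k=k^n\Big(c_k(0)\Big(\int_{X_0}u^2d\mathrm v+O(1/k)\Big)+O(k^{-q-1})\Big).
\]
For $k$ large, the left hand side is a polynomial in $k$ which is positive by (iv). So it is bounded below by a positive constant. Since $q\geq n$, we obtain $c_k(0)\geq\delta'k^{-n}$ with $\delta'>0$.

Now $c_k\to c$ in $C^1([0,t_0])$, and $c<0$ on $(0,t_0]$. Hence $c_k$ has a zero $t_k$ for $k$ large, and $t_k\to0$. The uniform Lipschitz bound on $c_k$ gives $t_k\geq\delta k^{-n}$.
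\end{proof}

Embed $X_{t_k}\simeq X$ in $\bP^{N_k-1}$ by an orthonormal basis for the metric of Lemma~\ref{lemAPPROX}. Since $c_k(t_k)=0$,
\[
\rho_k=k^n\big(1+b_k(t_k)/k\big)\big(1+O(k^{-q-2})\big)\quad\mbox{in }C^4 .
\]
The induced K\"ahler form is $k$ times the curvature form, plus $\frac{\sqrt{-1}}{2\pi}\partial\bar\partial\log\rho_k$. We denote the induced metric by $kg_k$. Then $g_k$ converges in $C^2$ to the metric of $\omega_0$. By orthonormality, we also have
\begin{equation}\label{eqM}
\big\|\bfM-(1+b_k(t_k)/k)^{-1}\mathrm{Id}\big\|=O(k^{-q-2}).
\end{equation}
As $N_k=O(k^n)$, every traceless Hermitian $B$ satisfies
\begin{equation}\label{eqGRAD}
\Big|\int_{X_{t_k}}h_B\,d\mathrm v\Big|\leq Ck^{n-q-2}\|B\| .
\end{equation}

\subsection{The second derivative}
The next lemma is the estimate of~\cite{PS}, in which we keep track of the dependence on the fiber.

\begin{lemma}\label{lemHESS}
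There is $p>0$, independent of $q$, such that for all large $k$ and all traceless Hermitian $B$,
\[
\int_{X_{t_k}}|V_B^\perp|^2d\mathrm v\geq k^{-p}\|B\|^2 .
\]
\end{lemma}

\begin{proof}
All norms and integrals are taken on $X_{t_k}$ with the metric $kg_k$. Let $\bar h$ be the mean value of $h_B$ and put $B'=B-\bar h\,\mathrm{Id}$. Then $V_{B'}=V_B$, and $\tr(B'^2)\geq\tr(B^2)\geq\|B\|^2$ because $B$ is traceless. By~\eqref{eqM},
\[
\frac12\|B\|^2\leq\int h_{B'^2}\leq C\int|V_B|^2+\int(h_B-\bar h)^2 .
\]
The metrics $g_k$ satisfy a uniform Poincar\'e inequality, and $V_B^\top$ is the gradient of the restriction of $h_B$. Hence
\begin{equation}\label{eqH1}
\|B\|^2\leq C\int|V_B^\perp|^2+Ck\int|V_B^\top|^2 .
\end{equation}
Since $V_B$ is holomorphic, $\bar\partial V_B^\top=-\bar\partial V_B^\perp$ is a contraction of $V_B^\perp$ with the second fundamental form. The scalar curvature of $kg_k$ is bounded, so the Gauss equation bounds the second fundamental form. Thus
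\begin{equation}\label{eqH2}
|\bar\partial V_B^\top|\leq C|V_B^\perp| .
\end{equation}

Finally, fix a metric on $X$. By (i) and ellipticity, $\|U\|_{L^2}\leq C\|\bar\partial U\|_{L^2}$ for all vector fields $U$ of type $(1,0)$ on $X$. The biholomorphism $X\to X_t$ is the flow of $\xi$ for the time $2\log t$, inside the compact set $\mX|_{[0,1]}$. It is therefore $Ct^{-p_1}$--bi-Lipschitz for some $p_1$ depending only on $\mX$. Transporting the inequality and rescaling, we find $p_0$, independent of $q$, such that
\begin{equation}\label{eqH3}
\int|V_B^\top|^2\leq Ck\,t_k^{-p_0}\int|\bar\partial V_B^\top|^2 .
\end{equation}
Combine~\eqref{eqH1}, \eqref{eqH2} and~\eqref{eqH3} with $t_k\geq\delta k^{-n}$. This gives the lemma with $p=np_0+3$.
\end{proof}

Now choose $q>n+p$. By~\eqref{eqGRAD} and Lemma~\ref{lemHESS}, Lemma~\ref{lemBAL} applies for all large $k$ with
\[
\varepsilon=Ck^{n-q-2},\qquad \eta=k^{-p},\qquad r=1/k .
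\]
So $e^BX_{t_k}$ is balanced for some $B$ with $\|B\|<1/k$. Since $(X_{t_k},L_{t_k})\simeq(X,L)$, the Chow point of $(X,L^k)$ is polystable, and it is stable by (i). The balanced metric divided by $k$ is $e^{2/k}$--bi-Lipschitz to $g_k$, which converges to the metric of $\omega_0$. This proves Theorem~\ref{theoCRIT}. \qed

\section{Applications}

\subsection{A family of Fano manifolds}
Let $\mX\subset\bP^{27}\times\bP^{11}\times\bP^{15}\times\bC$ be defined by $Q_t=Q'=0$, where
\[
Q_t=\sum_{j=1}^{12}x_jy_j^2+t\Big(\sum_{l=1}^{16}x'_l\Big)\Big(\sum_{j=1}^{12}y_j\Big)^2,\qquad Q'=\sum_{l=1}^{16}x'_l(y'_l)^7 .
\]
For each $(y,y',t)$, these are two independent linear equations in $(x,x')$. So $\mX$ is a $\bP^{25}$--bundle over $\bP^{11}\times\bP^{15}\times\bC$. By adjunction, $-K_{X_t}=\mO(26,10,9)$, which is ample. We take $\mL=\mO(26,10,9)$. The action
\[
\lambda\cdot(x,x',y,y',t)=(\lambda x,x',y,y',\lambda t)
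\]
makes $(\mX,\mL)$ a smooth degeneration of the manifold $X$ of Theorem~\ref{theoFANO}. On $X_0$, the weight of a monomial is its degree in $x$. We let $\Gamma=S_{12}\times S_{16}$ permute the indices $j$ and $l$.

Line bundles on the ambient product of projective spaces have no $H^1$ and no $H^2$. By the Koszul complex, $H^0(X_t,\mO(a,\beta,\beta'))$ is thus the piece of degree $(a,\beta,\beta')$ of $\bC[x,x',y,y']/(Q_t,Q')$.

Let $T\subset\Aut(X_0)$ be the $27$--dimensional torus of the diagonal transformations which preserve $Q_0$ and $Q'$ up to scalars.

\begin{lemma}\label{lemAUT}
We have $\Aut^0(X_0)=T$, and $\Aut^0(X)$ is trivial. Conditions {\rm (i)} and {\rm (ii)} of Theorem~\ref{theoCRIT} hold.
\end{lemma}

\begin{proof}
The group $\Aut^0(X_t)$ preserves the three hyperplane bundles. So a holomorphic vector field comes from a derivation $\theta$ which acts linearly on each of the three groups of variables and preserves the ideal. For degree reasons, $\theta Q_t=\alpha Q_t$ and $\theta Q'=\alpha'Q'$ with $\alpha,\alpha'\in\bC$.

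The second equation shows that $\theta$ preserves the span of the $x'_l$ and the span of the $(y'_l)^7$. Hence $\theta$ is diagonal in the $y'_l$, and then in the $x'_l$; write $\theta x'_l=a'_lx'_l$. In the same way, the first equation modulo $x'$ gives $\theta y_j=b_jy_j$ and $\theta x_j=(\alpha-2b_j)x_j+\ell_j(x')$, with $\ell_j$ linear. What remains of the first equation is
\[
\sum_j\ell_j(x')y_j^2+t(\theta-\alpha)\Big(\big(\textstyle\sum_lx'_l\big)\big(\sum_jy_j\big)^2\Big)=0 .
\]
For $t=0$ this gives $\ell_j=0$, so $\Aut^0(X_0)=T$. For $t\neq0$, the coefficients of $x'_ly_iy_j$, $i\ne j$, give $a'_l+b_i+b_j=\alpha$. So the $b_j$ are all equal to some $b$, the $a'_l$ are equal to $\alpha-2b$, and $\ell_j=0$. Then $\theta$ is a scalar on each group of variables and the vector field is zero.

Finally, a $\Gamma$--invariant element of the Lie algebra of $T$ is a scalar on each of $x$, $x'$, $y$, $y'$. It is thus a multiple of the generator of $\bC^*$.
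\end{proof}

\subsection{The Chow weight}

\begin{lemma}\label{lemCHOW}
For this degeneration, $\overline H=11$ and $\Ch_k>0$ for all large $k$.
\end{lemma}

\begin{proof}
Let $a+a'=26k$. The part of weight $a$ of $H^0(X_0,L_0^k)$ is the tensor product of the piece of bidegree $(a,10k)$ of $\bC[x,y]/(Q_0)$ and the piece of bidegree $(a',9k)$ of $\bC[x',y']/(Q')$. Put
\[
P=\tbinom{10k+11}{11},\quad P_-=\tbinom{10k+9}{11},\quad P'=\tbinom{9k+15}{15},\quad P'_-=\tbinom{9k+8}{15}.
\]
The first piece has dimension
\[
\binom{a+11}{11}P-\binom{a+10}{11}P_-=\frac{P-P_-}{11}\binom{a+10}{10}(a+e),\qquad e=\frac{11P}{P-P_-},
\]
and similarly for the second, with $e'=15P'/(P'-P'_-)$. Up to a factor independent of $a$, the weight $a$ therefore has multiplicity
\[
\binom{a+10}{10}\binom{a'+14}{14}(a+e)(a'+e').
\]

Let $\mathbb E$ be the expectation for the probability on $\{0,\dots,26k\}$ proportional to the product of these two binomial coefficients. It is the beta-binomial law with parameters $(26k;11,15)$. Put $m=a-11k$ and $\kappa=k+\frac12$. The classical formulas for the moments of this law give
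\[
\mathbb E(m)=0,\qquad \mathbb E(m^3)=\frac{(15-11)(2k+1)}{11+15+2}\,\mathbb E(m^2)=\frac{2\kappa}7\,\mathbb E(m^2).
\]
Since $(a+e)(a'+e')=(11k+e+m)(15k+e'-m)$, we obtain
\begin{equation}\label{eqMEAN}
\frac{w_k}{N_k}-11k=\frac{\mathbb E(m^2)}{\mathbb E\big((a+e)(a'+e')\big)}\Big(4k+e'-e-\frac{2\kappa}7\Big).
\end{equation}

Both $P_-/P$ and $P'_-/P'$ have the form $R=\prod_{s}\frac{\kappa-s}{\kappa+s}$. The numbers $s$ are $\frac12,\frac35$ in the first case and $\frac9{18},\frac{11}{18},\dots,\frac{21}{18}$ in the second. With $\sigma_i=\sum s^i$, we have $-\log R=2\sigma_1/\kappa+2\sigma_3/(3\kappa^3)+O(\kappa^{-5})$, whence
\[
\frac1{1-R}=\frac{\kappa}{2\sigma_1}+\frac12+\frac{\sigma_1^3-\sigma_3}{6\sigma_1^2\kappa}+O(\kappa^{-3}).
\]
The pair $(\sigma_1,\sigma_3)$ is $(\frac{11}{10},\frac{341}{1000})$ in the first case and $(\frac{35}6,\frac{3185}{648})$ in the second. Thus
\[
e=5\kappa+\frac{11}2+\frac3{2\kappa}+O(\kappa^{-3}),\qquad e'=\frac{9\kappa}7+\frac{15}2+\frac{128}{9\kappa}+O(\kappa^{-3}).
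\]
In the last factor of~\eqref{eqMEAN}, the terms of order $\kappa$ and $1$ cancel, and this factor equals
\[
\frac{229}{18\kappa}+O(\kappa^{-3}).
\]
The first factor is positive. It is bounded, because $\mathbb E(m^2)=O(k^2)$ and its denominator is at least $ee'$. The lemma follows.
\end{proof}

\begin{rem}
The cancellation of the terms of order $\kappa$ is the vanishing of the Futaki invariant of $X_0$. It amounts to the identity
\[
\frac{12}2-\frac{16}7=(16-12)\,\frac{12+16-2}{12+16},
\]
which explains our choice of dimensions and degrees. A symmetry of $X_0$ reversing the $\bC^*$--action would force $\Ch_k=0$ as well. As in~\cite{NP}, we need the Futaki invariant to vanish in the absence of such a symmetry.
\end{rem}

\subsection{The K\"ahler--Einstein metric on the central fiber}
We use the symmetries to reduce the problem to the quotient by $T$. For this method, applied to hypersurfaces of a similar shape, see~\cite{Su,Ca}.

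\begin{proposition}\label{propKE}
The manifold $X_0$ admits a $\Gamma\times S^1$--invariant K\"ahler--Einstein metric.
\end{proposition}

\begin{proof}
We apply Theorem~\ref{theoDS} with $G=T\rtimes\Gamma$. Put $z_j=x_jy_j^2$ and $z'_l=x'_l(y'_l)^7$. Let $Z\subset\bC^{12}$ and $Z'\subset\bC^{16}$ be the hyperplanes where the coordinates add up to zero. The open set of $X_0$ where all the $y_j$ and $y'_l$ are non-zero is
\[
U\simeq(\bC^*)^{26}\times\bP(Z\oplus Z').
\]
The torus $T$ acts on $U$ by translating the first factor and rescaling $Z$. Its invariant rational functions are the rational functions on $Y=\bP(Z)\times\bP(Z')\simeq\bP^{10}\times\bP^{14}$.

Let $v$ be a $G$--invariant divisorial valuation. Its restriction $v_0$ to $\bC(Y)$ is divisorial or trivial. By $\Gamma$--invariance, the numbers $v(y_j)$ are all equal. As the $y_j$ have no common zero, they are all $0$. For the same reason $v(y'_l)=0$, and $v_0(z_j)=v_0(z'_l)=0$ on $Y$. Also $v(x_j)=\mu$ and $v(x'_l)=\mu'$ do not depend on the indices, and $\min(\mu,\mu')=0$.

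Thus $v$ is centered on $U$. Blowing up $\bP(Z)$ and $\bP(Z')$ in $\bP(Z\oplus Z')$ gives a $\bP^1$--bundle over $Y$. The exceptional divisors over $\{z=0\}$ and $\{z'=0\}$ have log discrepancies $11$ and $15$. Being $T$--invariant, $v$ is the monomial extension of $v_0$ with weights $\mu$, $\mu'$ along these divisors and weight $0$ on $(\bC^*)^{26}$. Hence
\begin{equation}\label{eqA}
A_{X_0}(v)=A_Y(v_0)+11\mu+15\mu' .
\end{equation}

Two monomials of $H^0(X_0,L_0^k)$ have the same $T$--weight if and only if their quotient is a Laurent monomial in the ratios $z_i/z_j$ and $z'_i/z'_l$. So each weight space has the form
\[
\mathfrak m\cdot H^0(Y,\mO(p,p')),
\]
where $\mathfrak m$ is a monomial divisible by none of the $z_j$, $z'_l$. Counting degrees in $y$ and $y'$, we find $2p\leq10k$ and $7p'\leq9k$. If the elements of this space have degree $a$ in $x$ and $a'$ in $x'$, then
\[
v(\mathfrak mf)=v_0(f)+a\mu+a'\mu' .
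\]
By Lemma~\ref{lemBASIS}, the average of $v_0(f)$ over any basis of the weight space is at most $\frac{5k}{11}A_Y(v_0)$. The maximum defining $S_{X_0}(v)$ is attained at a basis of $T$--eigenvectors. By Lemma~\ref{lemCHOW}, the averages of $a/k$ and $a'/k$ over such a basis tend to $11$ and $15$. Therefore
\[
S_{X_0}(v)\leq\frac5{11}A_Y(v_0)+11\mu+15\mu' .
\]
With~\eqref{eqA}, this gives $A_{X_0}(v)-S_{X_0}(v)\geq\frac6{11}A_Y(v_0)$. The right hand side is positive unless $v_0$ is trivial. In that case $v$ is proportional to the valuation of the $\bC^*$--action or of its inverse. So $X_0$ is K\"ahler--Einstein.

Since $\Aut^0(X_0)=T$, Matsushima's Theorem shows that every K\"ahler--Einstein metric in $c_1(X_0)$ is invariant under the compact torus $T_c\subset T$. By~\cite{BM}, these metrics form a single orbit $T/T_c$. This is an affine space on which the finite group $\Gamma$ acts affinely, so $\Gamma$ fixes one of them.
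\end{proof}

\begin{proof}[Proof of Theorem~\ref{theoFANO}]
By Lemmas~\ref{lemAUT} and~\ref{lemCHOW} and Proposition~\ref{propKE}, Theorem~\ref{theoCRIT} applies. So $(X,-K_X)$ is asymptotically Chow stable and has no K\"ahler--Einstein metric. The group $\Aut(X)$ is linear algebraic with trivial identity component, hence finite.

It remains to check that $TX$ is stable. Stability is an open condition~\cite{Mar} and $X_t\simeq X$ for $t\ne0$, so it is enough to treat $X_0$. The bundle $TX_0$ is Hermitian--Einstein. If it were not stable, it would split into parallel subbundles. Being simply connected, $X_0$ would be a product $X'\times X''$ of Fano manifolds of positive dimension. Every elementary contraction of such a product is a contraction of one factor times the identity of the other. The bundle $X_0\to\bP^{11}\times\bP^{15}$ would then be trivial along the slices $\bP^{11}\times\{\mathrm{pt}\}$ or along the slices $\{\mathrm{pt}\}\times\bP^{15}$. But on each slice it is the projectivization of a vector bundle with a trivial summand and with non-zero first Chern class. Such a vector bundle is not projectively trivial.
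\end{proof}

\subsection{Ruled surfaces}

\begin{proof}[Proof of Theorem~\ref{theoSURF}]
Let $X_t$ be the blow-up of $C\times\bP^1$ at $(c_1,t)$, $(c_2,0)$, $(c_3,\infty)$, $(c_4,\infty)$. Define $L_t$ by the same formula as $L$, and denote by $(\alpha_1,\dots,\alpha_4)=(3,1,2,2)$ the multiplicities. The group $\bC^*$ acts on the family by rescaling $t$ and the affine coordinate $\zeta$ of $\bP^1$.

We have $L_0^2=90-18>0$. The degree of $L_0$ is $5$ on the general fiber and on the two fixed sections, and it is $\alpha_i$ or $5-\alpha_i$ on the components of the singular fibers. Every curve of $X_0$ degenerates to a sum of these invariant curves, so $L_0$ is ample by Nakai's criterion. Hence $L_t$ is ample for small $t$, and then for all $t$ by the action. We get a smooth degeneration of $(X,L)$, and we take $\Gamma$ trivial.

The holomorphic vector fields of $X_t$ are those of $\bP^1$ which vanish at $t$, $0$ and $\infty$. This gives (i) and (ii).

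For $k$ large and $0\leq a\leq5k$, the sections of weight $a$ on $X_0$ are the products of $\zeta^a$ with the sections of a line bundle of large degree on $C$. By Riemann--Roch, they form a space of dimension
\[
9k-1-\sum_{i=1,2}(k\alpha_i-a)_+-\sum_{i=3,4}(k\alpha_i-5k+a)_+ .
\]
We use $\sum_{a=0}^K(K-a)=K(K+1)/2$ and $\sum_{a=0}^Ka(K-a)=(K^3-K)/6$. The numbers $\alpha_1^i+\alpha_2^i-\alpha_3^i-\alpha_4^i$ are $0$, $2$, $12$ for $i=1,2,3$. We find
\[
N_k=36k^2-1,\qquad w_k-\frac{5k}2N_k=\Big(\frac54\cdot2-\frac{12}6\Big)k^3=\frac{k^3}2 .
\]
Therefore
\[
\Ch_k=\frac{k^2}{2(36k^2-1)}-\frac1{72}=\frac1{72\,(36k^2-1)}>0,
\]
which is (iv). Since $N_k$ has no linear term, $c_1(X_0)\cdot c_1(L_0)=0$. Since $\Ch_k=O(k^{-2})$, the Futaki invariant of $X_0$ vanishes. The action on $X_0$ is semi-free, so Theorem~\ref{theoLS} gives (iii). We conclude by Theorem~\ref{theoCRIT}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coroDIM}]
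Take the product of the degeneration above with $n-2$ copies of $(C,K_C)$. This changes neither the holomorphic vector fields nor the Chow weights, and the central fiber carries the product cscK metric. So Theorem~\ref{theoCRIT} applies again.
\end{proof}

\end{document}
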